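\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{String cohomology of symplectic varieties\\ and induced nilpotent orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\g{{\mathfrak g}}
\def\Q{{\mathbf Q}}
\def\C{{\mathbf C}}
\def\LL{{\mathbf L}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\St{\mathrm{St}}
\def\IC{\mathrm{IC}}
\def\IH{\mathrm{IH}}
\def\codim{\operatorname{codim}}
\def\mult{\operatorname{mult}}
\def\ord{\operatorname{ord}}

\begin{document}
\maketitle

\begin{center}
{\bf Introduction}
\end{center}

Let $X$ be a symplectic variety of dimension $2n$ in the sense of [Be].
A crepant resolution $\pi$ of $X$ is semismall, so $R\pi_*\Q[2n]$ is a
perverse sheaf. This sheaf carries the Springer correspondence when $X$ is a
nilpotent orbit closure [B-M], and the McKay correspondence when $X$ is a
quotient singularity [Kal 1]. Most symplectic varieties, however, have no
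crepant resolution. Its geometric substitute is a $\Q$-factorial
terminalization, and for nilpotent orbits Namikawa [Na 1] and Fu [Fu] showed
that these come from Lusztig--Spaltenstein induction. But a terminalization
does not supply the missing sheaf. For instance, $\C^4/\pm1$ is its own
terminalization, and its intersection cohomology does not see the conjugacy
class $-1$.

A numerical substitute is Batyrev's stringy $E$-function [Ba 1], and it is an
old problem to find a cohomology theory behind it. For quotient singularities
the answer is orbifold cohomology ([Ba 2], [D-L]); for toroidal singularities
see [B-B], [Bo-Ma]. For general singularities such a theory cannot satisfy
the hard Lefschetz theorem [M-P]. Moreover, the stringy $E$-function need not
be a polynomial, even for a nilpotent orbit closure. The aim of this paper is
to show that {\em every} symplectic variety nevertheless has a finite
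dimensional string cohomology.

Let $E$ be a prime divisor over $X$ with center $T\subset X$ and log
discrepancy $a(E)$. We shall see that $a(E)\geq\frac12\codim T$. Call $E$
{\em Lagrangian} when equality holds. There are only finitely many Lagrangian
divisors. Let $p_E:T_E\to X$ be the normalization of $T$ in the algebraic
closure of $\C(T)$ in $\C(E)$, and put
$$\cP_X:=\IC_X\oplus\bigoplus_{E\ \mathrm{Lagrangian}}p_{E*}\IC_{T_E}(-a(E)),
\qquad H^k_{st}(X):=H^{k-2n}(X,\cP_X).$$
Thus $\cP_X$ is a pure Hodge module of weight $2n$, and
$$H^k_{st}(X)=\IH^k(X)\oplus\bigoplus_E\IH^{k-2a(E)}(T_E)(-a(E)).$$
Batyrev's formula defines a class $\St_X$, which is a possibly infinite
integral combination of simple Hodge modules on $X$ (see (1.3)).
\vspace{0.15cm}

{\bf Theorem}. {\em Let $X$ be a symplectic variety of dimension $2n$.}

(1) {\em The class $\St_X$ equals $[\cP_X]$ plus terms of weight $<2n$.
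If $\St_X$ is a finite sum, then $\St_X=[\cP_X]$.}

(2) {\em For every proper birational morphism $f:Y\to X$ of symplectic
varieties, $Rf_*\cP_Y\cong\cP_X$. In particular $\cP_X\cong Rf_*\Q_Y[2n]$ when
$f$ is a crepant resolution.}

(3) {\em If $X$ is the quotient of a smooth symplectic variety by a finite
group of symplectic automorphisms, $H^*_{st}(X)$ is its orbifold cohomology.}

(4) {\em If $X$ is projective, $H^*_{st}(X)$ has a pure Hodge structure and
satisfies Poincar\'e duality and hard Lefschetz. As a graded Hodge structure,
it is a birational invariant of projective symplectic varieties.}

(5) {\em If a nilpotent orbit $\cO$ is induced from an orbit $\cO'$ in a Levi
subalgebra by a birational generalized Springer map, then the sheaf attached
to $\cO$ is the parabolic induction of the sheaf attached to $\cO'$.}
\vspace{0.15cm}

By (2) and (3), the McKay correspondence holds for every crepant partial
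resolution of a symplectic quotient singularity, smooth or not. By (5), every
nilpotent orbit carries a representation of the Weyl group for which
birational induction of orbits becomes ordinary induction of representations.
For the Springer representation one has only truncated induction [L-S].
We determine the sheaf of an arbitrary orbit in terms of its Jacobson--Morozov
resolution (2.3.1).

Batyrev conjectured in [Ba 1] that stringy Hodge numbers are non-negative
whenever the stringy $E$-function is a polynomial. For symplectic varieties,
(1) proves this when $\St_X$ itself is a finite sum, and in general outside a
band around the middle degree (2.2.3). The conjecture inside that band is not
settled here, and we do not construct a product on $H^*_{st}$. Earlier
positivity results are in [S-V] and [Ol]. The closest is that of Schepers and
Veys on isolated singularities with large discrepancies; combined with our
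inequality for $a(E)$, it already gives non-negativity for isolated symplectic
singularities.

The inequality for $a(E)$ extends Kaledin's semismallness theorem [Kal 2], and
the shape of $\cP_X$ is modelled on the decomposition theorem for semismall
maps ([B-M], [dC-M]). Playing a degree bound against duality is the device of
Kazhdan and Lusztig, used for stringy invariants of toric hypersurfaces in
[B-B]. The proof of (3) follows Ito and Reid [I-R].
\vspace{0.15cm}

{\bf Notations and convention}. Varieties are irreducible and defined over
$\C$. A normal variety $X$ is {\em symplectic} if $X_{reg}$ has a symplectic
form $\omega$ which extends to a regular form on a resolution. Then $\omega^n$
trivializes $K_X$, and $X$ has canonical singularities. Prime divisors over $X$
are identified with their valuations, and $a(E)=1+\ord_E(\omega^n)\geq1$.
Neither $a(E)$ nor $\cP_X$ depends on $\omega$. We write $\IC_Z$ for the
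intersection Hodge module of $Z$, which has weight $\dim Z$. For mixed Hodge
modules we refer to [Sa].
\vspace{0.2cm}

\begin{center}
{\bf \S 1}. {\bf Preliminaries}
\end{center}

(1.1) {\em Symplectic leaves}: We use three known facts.

(a) For any morphism $Z\to X$ of varieties with klt singularities there is a
pull-back of reflexive differential forms. It is compatible with composition
and agrees with the usual pull-back where source and target are smooth
([Ke], Theorem 5.2). So $\omega$ induces a 2-form $\omega_T$ on the smooth
locus of each subvariety $T\subset X$. If $Z$ dominates $T$, the pull-back of
$\omega$ to $Z$ is generically the pull-back of $\omega_T$.

(b) A symplectic variety is a finite disjoint union of smooth, connected,
locally closed Poisson subvarieties with non-degenerate bracket, called
{\em leaves}. Every irreducible closed Poisson subvariety is the closure of a
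leaf [Kal 2].

(c) There is a log resolution $\pi:\tilde X\to X$ to which every local vector
field on $X$ lifts as a vector field tangent to all exceptional divisors
([G-K-K], Corollary 4.7).

For a leaf $S$, the form $\omega_S$ is non-degenerate. Indeed, take $\pi$ as in
(c) and a component $Z$ of $\pi^{-1}(S)$ dominating $S$. The Hamiltonian vector
field $H_g$ of a local function $g$ is tangent to $S$, so its lift is tangent
to $Z$. Restricting $\iota_{H_g}\omega=dg$ to $Z$ and using (a), we get
$\iota_{H_g}\omega_S=d(g|_S)$ for all $g$.

Let $f:Y\to X$ be a proper birational morphism of symplectic varieties. The
exceptional divisor $K_Y-f^*K_X$ is effective and linearly trivial, hence zero.
So $f^*\omega$ is a symplectic form on $Y_{reg}$, and we use it to define the
leaves of $Y$. The next lemma is a stratified form of semismallness
(cf. [Kal 2], [Ti]).
\vspace{0.15cm}

{\bf Lemma (1.1.1)}. {\em Let $M$ be a pure Hodge module on $Y$ whose
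cohomology sheaves are locally constant on each leaf. Then $Rf_*M$ is a pure
Hodge module of the same weight.}

{\em Proof}. Let $T\subset X$ be a closed subvariety, $S$ a leaf of $Y$, and
$Z$ a component of $S\cap f^{-1}(T)$ dominating $T$. At a general point
$z\in Z$, the tangent space to the fiber of $Z\to T$ is $\omega_S$-orthogonal
to $T_zZ$, by (a). Hence $\dim Z-\dim T\leq\dim S-\dim Z$. For general
$x\in T$ this says
$$2\dim(S\cap f^{-1}(x))\leq\dim S-\dim T.$$
Since $M|_S$ lies in degrees $\leq-\dim S$, we get
$H^k_c(S\cap f^{-1}(x),M)=0$ for $k>-\dim T$. This holds for all $S$, so
$Rf_*M$ satisfies the support condition for perverse sheaves. The cosupport
condition follows, because $M$ is self-dual up to a Tate twist. Purity is
preserved by proper direct images.
\vspace{0.2cm}

(1.2) {\em Lagrangian divisors}
\vspace{0.15cm}

{\bf Proposition (1.2.1)}. {\em Let $E$ be a prime divisor over $X$ with
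center $T$. Then $a(E)\geq\frac12\codim T$. If equality holds, $T$ is the
closure of a leaf.}

{\em Proof}. Put $d=\dim T$ and realize $E$ on a resolution of $X$. At a
general point of $E$ choose coordinates
$$y_1,\dots,y_d,\quad t,\quad z_1,\dots,z_{2n-d-1},$$
where $E=\{t=0\}$ and the $y_i$ are functions on $X$ which restrict to
coordinates on $T$. By (1.1)(a), $\omega|_E$ involves only the
$dy_i\wedge dy_j$. Therefore
$$\omega=\sum c_{ij}\,dy_i\wedge dy_j+dt\wedge\alpha+t\beta$$
with $c_{ij}$, $\alpha$, $\beta$ regular. Let $R$ be the discrete valuation
ring obtained by adjoining $s=\sqrt t$ to the local ring of $E$, and consider
the frame
$$dy_i,\qquad s^{-1}dt,\qquad s\,dz_j .$$
By the formula above, the matrix of $\omega$ in this frame has entries in $R$.
The exterior product of the frame is $s^{2n-d-2}$ times the coordinate volume
form. Thus $\ord_E(\omega^n)\geq\frac12(2n-d)-1$, which is the inequality.

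If equality holds, the matrix of $\omega$ is invertible over $R$. Let
$g\in\cO_{X,T}$. Since $g|_E$ comes from $T$, each $\partial g/\partial z_j$ is
divisible by $t$, and $dg$ has coefficients in $R$ in our frame. If
$g'\in\cO_{X,T}$ vanishes on $T$, then $g'$ is divisible by $t$, and $dg'$ has
coefficients in $sR$. So $\{g',g\}$ vanishes on $E$, hence on $T$. Thus $T$ is
a Poisson subvariety, and (1.1)(b) applies.
\vspace{0.15cm}

{\bf Lemma (1.2.2)}. {\em Let $\pi:\tilde X\to X$ be any resolution, and let
$K$ be the divisor of $\omega^n$ on $\tilde X$. Let $T\neq X$ be a closed
subvariety. Every irreducible component $F$ of $\pi^{-1}(T)$ which dominates
$T$ satisfies
$$\codim F+\mult_FK\geq\tfrac12\codim T.$$
The Lagrangian divisors with center $T$ are exactly the valuations $\ord_F$ for
which equality holds. In particular, $X$ has only finitely many Lagrangian
divisors.}

{\em Proof}. The left hand side is $a(\ord_F)$, so the inequality follows from
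(1.2.1). Let $E$ be Lagrangian with center $T$. Let $C$ be its center on
$\tilde X$, and choose a component $F\supset C$. The log discrepancy of $E$
over the smooth variety $\tilde X$ is at least $\codim C$, with equality only
for $E=\ord_C$. As $K$ is effective,
$$a(E)\geq\codim C+\mult_CK\geq\codim F+\mult_FK\geq\tfrac12\codim T=a(E).$$
Hence $C=F$ and $E=\ord_F$. By (1.2.1) only finitely many $T$ occur.
\vspace{0.15cm}

For $E=\ord_F$, the points of $T_E$ over a general $x\in T$ correspond to the
irreducible components of the fiber of $F\to T$ over $x$.
\vspace{0.2cm}

(1.3) {\em The stringy class}: Let $K(X)$ be the Grothendieck group of mixed
Hodge modules on $X$. It is free abelian on the simple pure Hodge modules,
hence graded by weight. It is also a free $\mathbf Z[\LL^{\pm1}]$-module, where
$\LL$ is the Tate twist $(-1)$, which raises weights by $2$. Let $K(X)_{loc}$
be obtained by inverting all $\LL^a-1$, $a\geq1$. Expanding in powers of
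$\LL^{-1}$, we write each element of $K(X)_{loc}$ uniquely as a possibly
infinite integral combination of simple Hodge modules, its {\em constituents}.
Up to Tate twist they are finite in number, and their weights are bounded
above.

Let $\pi:\tilde X\to X$ be a resolution and $\sum E_i$ a simple normal crossing
divisor containing the exceptional locus. Put $a_i=a(E_i)$,
$E_I=\bigcap_{i\in I}E_i$ and $E_I^\circ=E_I\setminus\bigcup_{j\notin I}E_j$.
Define
\begin{align}
\St_X&:=\sum_I[R\pi_!\Q_{E_I^\circ}]\prod_{i\in I}\frac{\LL-1}{\LL^{a_i}-1}
\label{open}\\
&\phantom{:}=\sum_I[R\pi_*\Q_{E_I}]\prod_{i\in I}\frac{\LL-\LL^{a_i}}{\LL^{a_i}-1}.
\label{closed}
\end{align}
This is the Hodge realization of a motivic integral relative to $X$. It is
independent of the choices by the change of variables formula (see [Lo]).
Taking compactly supported cohomology and then Hodge--Deligne polynomials, one
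obtains Batyrev's $E_{st}(X;u,v)$. If $f:Y\to X$ is as in (1.1), a common
resolution shows that $f_*\St_Y=\St_X$.

Let $D$ be Verdier duality followed by multiplication by $\LL^{2n}$. It acts
on $K(X)_{loc}$, inverts $\LL$, and sends a simple module of weight $w$ to one
of weight $4n-w$. It multiplies $[R\pi_*\Q_{E_I}]$ by $\LL^{|I|}$, while
inverting $\LL$ multiplies each fraction in (\ref{closed}) by $\LL^{-1}$.
So, as in [Ba 1],
\begin{equation}\label{dual}
D(\St_X)=\St_X .
\end{equation}
Clearly $D[\cP_X]=[\cP_X]$ as well.
\vspace{0.15cm}

{\bf Lemma (1.3.1)}. {\em The cohomology sheaves of every constituent of
$\St_X$ are locally constant on each leaf.}

{\em Proof}. Use (\ref{closed}) for the resolution of (1.1)(c). Hamiltonian
vector fields span the tangent spaces of a leaf $S$, and their local flows lift
to $\tilde X$ preserving each $E_I$. So the proper map
$E_I\cap\pi^{-1}(S)\to S$ is topologically locally trivial, and
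$R\pi_*\Q_{E_I}$ has locally constant cohomology on $S$. By the decomposition
theorem, its constituents are direct summands up to shift, and so they have
the same property.
\vspace{0.2cm}

(1.4) {\em Generic restriction}: Let $T\subset X$ be a closed subvariety of
dimension $d$. Restricting a class $\xi\in K(X)_{loc}$ to a small dense open
subset of $T$, we get a combination $\xi|_T$ of simple polarizable variations
of Hodge structure. Its weights will mean the pointwise weights. Let $M$ be
simple of weight $w$ with support $T'$.

(a) If $T'=T$, then $M$ is the intermediate extension of $V[d]$ for a simple
variation $V$ of weight $w-d$, and $[M]|_T=(-1)^d[V]$.

(b) If $T'\supsetneq T$, then $[M]|_T$ has weights $<w-d$. Indeed, the stalks
of $\mathcal H^jM$ have weights $\leq w+j$, and at a general point of $T$ they
vanish for $j\geq-d$.

(c) In all other cases $[M]|_T=0$.
\vspace{0.2cm}

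\begin{center}
{\bf \S 2.} {\bf Main Results}
\end{center}

(2.1) We first identify the part of highest weight in $\St_X$.
\vspace{0.15cm}

{\bf Proposition (2.1.1)}. {\em All constituents of $\St_X-[\cP_X]$ have weight
$<2n$. If they are finite in number, then $\St_X=[\cP_X]$.}

{\em Proof}. Write $\St_X=\sum_T\St^T$ and $\cP_X=\bigoplus_T\cP^T$ according
to the supports of the constituents. We show, by descending induction on
$d=\dim T$, that $\St^T-[\cP^T]$ has weights $<2n$. For $T=X$ this class is
zero, because $\St_X$ is generically $[\Q]$.

Let $T\neq X$. By induction, $\St^{T'}$ has weights $\leq2n$ for all
$T'\supsetneq T$. By (1.4), $\St_X|_T$ and $\St^T|_T$ then agree in weights
$\geq2n-d$. So it is enough to prove that
\begin{equation}\label{goal}
\St_X|_T=[\cP^T]|_T+(\text{terms of weight}<2n-d).
\end{equation}

Choose the resolution in (\ref{open}) so that $\pi^{-1}(T)$ is a union of some
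of the $E_i$. By (1.2.2), every Lagrangian divisor with center $T$ is among
them. Let $x\in T$ be general. If $E_I^\circ\cap\pi^{-1}(x)$ is non-empty, then
$I$ contains an index $i_0$ with $\pi(E_{i_0})=T$, and this fiber has dimension
$2n-|I|-d$. Its compactly supported cohomology has weights at most twice this
dimension. The expansion of $(\LL-1)/(\LL^a-1)$ starts with $\LL^{1-a}$.
Therefore the $I$-th term of (\ref{open}) has, at $x$, weights at most
$$2(2n-|I|-d)+2\sum_{i\in I}(1-a_i)=2\Big(2n-d-\sum_{i\in I}a_i\Big).$$
We have $a_{i_0}\geq\frac12(2n-d)$ by (1.2.1), and all $a_i$ are positive. So
this number is at most $2n-d$, with equality only when $I=\{i_0\}$ and
$E=E_{i_0}$ is Lagrangian.

In that case $2n-d=2a(E)$, so $d$ is even. The part of weight $2n-d$ is the top
compactly supported cohomology of the fibers of $E^\circ\to T$, multiplied by
$\LL^{1-a(E)}$. This is the permutation local system on the components of the
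fibers, twisted by $(-a(E))$. It is therefore the generic restriction of
$p_{E*}\IC_{T_E}(-a(E))$. Summing over $E$ gives (\ref{goal}).

For the last statement, $\St_X-[\cP_X]$ is fixed by $D$, by (\ref{dual}). If it
is a finite sum, we may apply $D$ term by term. Its weights are then both $<2n$
and $>2n$, so it is zero.
\vspace{0.15cm}

{\bf Proposition (2.1.2)}. {\em Let a finite group $\Gamma$ act faithfully and
symplectically on a smooth symplectic variety $V$, with quotient variety
$X=V/\Gamma$. The Lagrangian divisors of $X$ correspond bijectively to the
conjugacy classes of pairs $(\gamma,F)$, where $\gamma\neq1$ and $F$ is a
component of $V^\gamma$. Here $a(E)=\frac12\codim F$, and $T_E$ is the quotient
of $F$ by the stabilizer of the pair. Consequently
$$H^k_{st}(X)=\Big(\bigoplus_{\gamma\in\Gamma}\ \bigoplus_{F\subset V^\gamma}
H^{k-\codim F}(F,\Q)(-\tfrac12\codim F)\Big)^\Gamma .$$}

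{\em Proof}. Let $E$ be a divisor over $X$ and $\tilde E$ a divisor over $V$
lying above it, with center $C\subset V$. The inertia group of $\tilde E$ is
cyclic, say of order $m$, and $a(E)=a_V(\tilde E)/m$. Let $\gamma$ be the
generator which multiplies a uniformizer by $\zeta=e^{2\pi i/m}$ to first
order. Then $C$ lies in a component $F$ of $V^\gamma$.

Choose regular parameters $x_j$ of $\cO_{V,C}$ with
$\gamma^*x_j=\zeta^{b_j}x_j$ and $1\leq b_j\leq m$. The number
$\ord_{\tilde E}(x_j)$ is positive and congruent to $b_j$ modulo $m$. Hence
$$a(E)\geq\frac1m\sum_j\ord_{\tilde E}(x_j)\geq\frac1m\sum_jb_j
=\tfrac12\codim_VF+\codim_FC .$$
The first inequality says that the divisor $\prod x_j=0$ is log canonical; it
is an equality only for monomial valuations. The last equality holds because
$\gamma$ is symplectic, so that the exponents $b_j<m$ occur in pairs $b$,
$m-b$. Thus, if $E$ is Lagrangian, then $C=F$ and $\tilde E$ is the monomial
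valuation with weights $b_j$, for any such choice of parameters.

Conversely, take $(\gamma,F)$ with $\gamma$ of order $m>1$, and define $x_j$
and $b_j$ along $F$ as above. The $b_j$ have greatest common divisor $1$,
because they come in pairs with sum $m$ and $\gamma$ acts faithfully on the
normal space. Let $\tilde E$ be the exceptional divisor of the weighted blow-up
with weights $b_j$. Then $\gamma$ acts trivially on $\tilde E$, and by $\zeta$
on a uniformizer. If the inertia group has order $m'$, then
$a(E)=\frac m{2m'}\codim F$. So $m'=m$ by (1.2.1), and $E$ is Lagrangian.

The two constructions are mutually inverse and $\Gamma$-equivariant. Finally,
$\C(F)$ is algebraically closed in $\C(\tilde E)$, which gives the description
of $T_E$. As $T_E$ has quotient singularities, its intersection cohomology is
its ordinary cohomology.
\vspace{0.2cm}

(2.2) We now prove that $\cP_X$ is unchanged by crepant modifications.
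\vspace{0.15cm}

{\bf Theorem (2.2.1)}. (1) {\em If $f:Y\to X$ is a proper birational morphism
of symplectic varieties, then $Rf_*\cP_Y\cong\cP_X$.}

(2) {\em If $X$ is projective, then $H^k_{st}(X)$ is a polarizable Hodge
structure of weight $k$, and $H^*_{st}(X)$ satisfies Poincar\'e duality and the
hard Lefschetz theorem for every ample class.}

(3) {\em If $X$ and $X'$ are birational projective symplectic varieties, then
$H^k_{st}(X)\cong H^k_{st}(X')$ as Hodge structures for all $k$.}

{\em Proof}. (1) By (1.3.1) and (1.1.1), $Rf_*$ takes each constituent of
$\St_Y$ to a pure Hodge module of the same weight. We can therefore compare
the parts of weight $2n$ in the equality $f_*\St_Y=\St_X$. By (2.1.1) we find
that $Rf_*\cP_Y$ is a pure Hodge module with the same class as $\cP_X$. Pure
Hodge modules are semisimple, so the two are isomorphic.

(2) These properties hold for $\IH^*(X)$ and for each $\IH^*(T_E)$. An ample
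class stays ample on $T_E$ since $p_E$ is finite. Each summand is centered in
degree $\dim T_E+2a(E)=2n$.

(3) By [BCHM], $X$ and $X'$ have $\Q$-factorial terminalizations $Y$ and $Y'$.
They are birational minimal models, so they are connected by a sequence of
flops $Y_i\to Z_i\leftarrow Y_{i+1}$ [Kaw]. All $Y_i$ and $Z_i$ are normal and
isomorphic to $Y$ in codimension one. Hence the form of $Y$ is symplectic on
their smooth loci, and it is regular on a common resolution. So they are
symplectic varieties, and we apply (1) to each morphism in the chain.
\vspace{0.15cm}

{\bf Corollary (2.2.2)}. {\em Let $\Gamma\subset Sp(V)$ be a finite group and
$Y\to V/\Gamma$ any crepant partial resolution. Then $H^k_{st}(Y)=0$ for odd
$k$, and $\dim H^{2k}_{st}(Y)$ is the number of conjugacy classes of elements
$\gamma$ with $\codim V^\gamma=2k$.}

{\em Proof}. Combine (2.2.1)(1) and (2.1.2).
\vspace{0.15cm}

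When $X$ is projective and $E_{st}(X;u,v)$ is a polynomial, its stringy Hodge
numbers are defined by $E_{st}=\sum(-1)^{p+q}h^{p,q}_{st}u^pv^q$.
\vspace{0.15cm}

{\bf Corollary (2.2.3)}. {\em Let $X$ be a projective symplectic variety such
that $E_{st}(X;u,v)$ is a polynomial. The equality
$$h^{p,q}_{st}(X)=h^{p,q}\big(H^{p+q}_{st}(X)\big),$$
and hence $h^{p,q}_{st}(X)\geq0$, holds in each of the following cases:}

(a) {\em $\St_X$ is a finite sum, and $p,q$ are arbitrary;}

(b) {\em a $\Q$-factorial terminalization $Y$ of $X$ has singular locus of
dimension at most $s$, and $|p+q-2n|\geq s$.}

{\em Proof}. Case (a) follows from (2.1.1). In case (b), let $R(u,v)$ be
$E_{st}(X)$ minus the Hodge--Deligne polynomial of $H^*_{st}(X)$. By
(2.2.1)(1), it is computed by the cohomology of $\St_Y-[\cP_Y]$. The
constituents of this class are supported on $\mathrm{Sing}(Y)$ and have weight
$<2n$. Their cohomology lies in degrees $\leq s$, so it has weight $<2n+s$.
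Thus every monomial $u^pv^q$ of the polynomial $R$ has $p+q<2n+s$. By
(\ref{dual}), $R(u,v)=(uv)^{2n}R(u^{-1},v^{-1})$, so also $p+q>2n-s$.
\vspace{0.15cm}

By [Na 2] one can always take $s=2n-4$. If $Y$ has isolated singularities,
then (b) covers all $p$ and $q$.
\vspace{0.2cm}

(2.3) We turn to nilpotent orbits. Let $G$ be a connected reductive group with
Lie algebra $\g$ and Weyl group $W$. Let $\cO\subset\g$ be a nilpotent orbit of
dimension $2n$. The normalization $\tilde\cO$ of $\bar\cO$ is a symplectic
variety [Pa]. Let $\cP_\cO$ be the direct image of $\cP_{\tilde\cO}$ in the
nilpotent cone, regarded as a semisimple perverse sheaf. Put
$$M(\cO):=\mathrm{Hom}(\mathrm{Spr},\cP_\cO),$$
where $\mathrm{Spr}$ is the Springer sheaf. This is a representation of $W$.

Let $\g=\bigoplus\g_i$ be the grading given by an $sl_2$-triple for $\cO$, let
$P$ be the parabolic subgroup with Lie algebra $\g_{\geq0}$, and let
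$$\mu:G\times^P\g_{\geq2}\to\bar\cO$$
be the Jacobson--Morozov resolution (cf. [Na 1], (1.1)). We have
$n=\dim\g_{\geq2}+\frac12\dim\g_1$. Fix a non-degenerate invariant form on
$\g$. For $x\in\g_{\geq2}$, let $\mathrm{Pf}(x)$ be the Pfaffian of the form
$\langle x,[\cdot,\cdot]\rangle$ on $\g_{-1}$. It has degree
$\frac12\dim\g_1$ and depends only on the $\g_2$-component of $x$.

The divisor $K$ of $\omega^n$ on $G\times^P\g_{\geq2}$ is given by
$\mathrm{Pf}=0$ (cf. [Pa]). Indeed, the tangent space at $[1,x]$ is
$\g_{\leq-2}\oplus\g_{-1}\oplus\g_{\geq2}$. The last summand is isotropic,
orthogonal to $\g_{-1}$, and paired perfectly with $\g_{\leq-2}$ independently
of $x$.

Finally, choose a Borel subgroup $B\subset P$ containing a maximal torus
adapted to the grading. Let $\mathfrak u$ be the nil-radical of
$\mathrm{Lie}(B)$, and put $\mathfrak u_w=w^{-1}\mathfrak u$.
\vspace{0.15cm}

{\bf Theorem (2.3.1)}. (1) {\em Let $Q$ be a parabolic subgroup with Levi
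subgroup $L$ and nil-radical $\mathfrak n$. Let $\cO'$ be a nilpotent orbit of
$L$ for which the generalized Springer map
$G\times^Q(\mathfrak n+\bar\cO')\to\bar\cO$ is birational. Then
$$\cP_\cO\cong\mathrm{Ind}_L^G\,\cP_{\cO'},\qquad
M(\cO)\cong\mathrm{Ind}_{W_L}^WM(\cO').$$}

(2) {\em For every $\cO$ one has
$\cP_\cO=\bigoplus_{\cO_1\subset\bar\cO}\IC(\cO_1,\mathcal L_{\cO_1})$. Here
$\mathcal L_{\cO_1}$ is the permutation local system on the irreducible
components of the fibers of $F\to\cO_1$, where $F$ runs through the components
of $\mu^{-1}(\cO_1)$ such that
$$\codim F+\mult_F\mathrm{Pf}=\tfrac12(\dim\cO-\dim\cO_1).$$
The skyscraper sheaf at $0$ occurs exactly once.}

(3) {\em The dimension of $M(\cO)$ is the number of $w\in W/W_P$ for which
$\mathrm{Pf}$ vanishes along $\g_2\cap\mathfrak u_w$ to order exactly
$\frac12\dim\g_1-\dim(\g_1\cap\mathfrak u_w)$.}

{\em Proof}. (1) The normalization $Y$ of $G\times^Q(\mathfrak n+\bar\cO')$ is
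symplectic ([Na 1], Lemma (1.2.4)). Over each translate of the big cell of
$G/Q$, it is the product of $\tilde\cO'$ with an affine space. The Lagrangian
divisors of this product are finite in number, so they are invariant under
translations of the affine space. Hence they are the products of the affine
space with the Lagrangian divisors $E'$ of $\tilde\cO'$. For the same reason
each $E'$ is $L$-invariant. Thus the Lagrangian divisors $E$ of $Y$ correspond
to the $E'$, with $a(E)=a(E')$ and
$T_E=G\times^Q(\mathfrak n\times T_{E'})$. So the direct image of $\cP_Y$ in
$\g$ is, by definition, $\mathrm{Ind}_L^G\cP_{\cO'}$. It is $\cP_\cO$ by
(2.2.1)(1). The second formula follows because
$\mathrm{Hom}(\mathrm{Spr},-)$ turns parabolic induction into induction from
$W_L$ to $W$ [Lu].

(2) The formula is (1.2.2) applied to $\mu$. The fiber $\mu^{-1}(0)=G/P$ is
irreducible, and for it the left hand side is
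$\dim\g_{\geq2}+\frac12\dim\g_1=n$.

(3) For an irreducible closed subset $Z\subset\mu^{-1}(\mathfrak u)$, put
$\delta(Z)=\dim Z-\mult_ZK$. We count in two ways those $Z$ with
$\delta(Z)=n$.

The generic point of $Z$ lies in a component $F$ of some $\mu^{-1}(\cO_1)$. The
map $F\to\cO_1$ is a homogeneous fiber bundle, and $\cO_1\cap\mathfrak u$ has
pure dimension $\frac12\dim\cO_1$ [Sp]. So, by (1.2.2),
$$\delta(Z)\leq\dim F-\tfrac12\dim\cO_1-\mult_FK\leq n .$$
Equality holds exactly when $F$ is as in (2) and $Z$ is the closure of a
component of $F\cap\mu^{-1}(\mathfrak u)$. Here we use that the $G$-translates
of such a component are dense in $F$, so that the two multiplicities agree.
Fix $e\in\cO_1$. These components correspond to the orbits of the centralizer
of $e$ on pairs consisting of a component of the Springer fiber of $e$ and a
component of the fiber of $F$ over $e$. By (2) and the decomposition of
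$\mathrm{Spr}$ [B-M], their total number is $\dim M(\cO)$.

On the other hand, the part $Z_w$ of $\mu^{-1}(\mathfrak u)$ over $BwP/P$ is a
vector bundle with fiber $\g_{\geq2}\cap\mathfrak u_w$. The cell has dimension
$\dim\g_{\geq1}-\dim(\g_{\geq1}\cap\mathfrak u_w)$. Hence
$$\delta(\bar Z_w)=n+\tfrac12\dim\g_1-\dim(\g_1\cap\mathfrak u_w)
-\mult_{\g_2\cap\mathfrak u_w}\mathrm{Pf}.$$
Every $Z$ lies in some $\bar Z_w$, and $\delta$ increases strictly under proper
inclusions. So $\delta(Z)=n$ forces $Z=\bar Z_w$, and (3) follows.
\vspace{0.15cm}

By [Na 1] and [Fu], every orbit is induced as in (1) from an orbit $\cO'$
(possibly $\cO$ itself) such that $\tilde\cO'$ is $\Q$-factorial and terminal.
The case $\cO'=0$ is that of a crepant resolution, where we recover
$M(\cO)=\mathrm{Ind}_{W_L}^WM(0)$ as in [B-M]. The following examples lie at
the other extreme.
\vspace{0.2cm}

{\bf Example (2.4)}. Let $\g=sp(2m)$, and let $\cO_k$ be the orbit of Jordan
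type $[2^k,1^{2m-2k}]$. It has dimension $k(2m-k+1)$. For $0<k<m$, the variety
$\tilde\cO_k$ is singular, $\Q$-factorial and terminal ([Na 1], (1.4.3)). The
space $\g_2$ consists of the symmetric $k\times k$ matrices, and
$\mathrm{Pf}=\det^{m-k}$. The set $\mu^{-1}(\cO_j)$ is the locus of rank $j$,
and its fibers over $\cO_j$ are irreducible. With $i=k-j$ we have
$$\codim\mu^{-1}(\cO_j)+\mult\mathrm{Pf}=\tfrac12i(i+1)+(m-k)i
=\tfrac12(\dim\cO_k-\dim\cO_j).$$
Therefore
$$\cP_{\cO_k}=\IC_{\bar\cO_k}\oplus\IC_{\bar\cO_{k-1}}\oplus\dots\oplus\IC_{\{0\}}.$$
For $k=1$ this is the McKay correspondence for $\C^{2m}/\pm1$. For $k=m$ it is
the decomposition theorem for the cotangent bundle of the Lagrangian
Grassmannian.

Next let $\cO$ be the minimal orbit of a simple Lie algebra. Then
$\cP_\cO=\IC_{\bar\cO}\oplus\IC_{\{0\}}$, while the stalk of $\St_{\bar\cO}$ at
$0$ is $[G/P](\LL-1)/(\LL^n-1)$. In type $E_8$ this stalk has Euler number
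$240/29$. So the terms of lower weight in (2.1.1) can really occur, and no
complex of sheaves represents the whole stringy class.

\end{document}
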